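\documentclass[11pt, reqno]{amsart}

\usepackage{amsfonts, amssymb}
\usepackage{hyperref}
\usepackage{parskip}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{{\mathbf{R}}}
\newcommand{\rr}{{\mathbf{R}^2}}
\newcommand{\Z}{{\mathbf{Z}}}
\newcommand{\Sp}{{\mathbf{S}}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nrm}[1]{\lVert #1 \rVert}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}

\title[Schr\"odinger maps without the heat flow]{Conditional global regularity of
Schr\"odinger maps: a short proof without the heat flow}
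\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\varphi$ be a smooth $H_Q^\infty$ solution of the Schr\"odinger map equation
\[
\partial_t \varphi = \varphi \times \Delta \varphi
\]
from $\mathbf{R}^2$ to $\mathbf{S}^2$. We give a short proof that if $\nabla \varphi$
belongs to $L^4_{t,x}$ over the maximal interval of existence, then $\varphi$ is global and
each of its Sobolev norms stays below a constant multiple of its initial value. This contains
P.~Smith's conditional regularity theorem, and requires neither subthreshold energy nor energy
dispersion. The main step is the ordinary $L^4$ Strichartz estimate for the magnetic
Schr\"odinger operator in the Coulomb gauge. It follows from a weighted mass identity and a
change of gauge adapted to the direction of propagation.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction} \label{S:Intro}

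The subject of this paper is the Cauchy problem
\begin{equation}
\begin{cases}
\partial_t \varphi &= \quad \varphi \times \Delta \varphi \\
\varphi(0, x) &= \quad \varphi_0(x)
\end{cases}
\label{SM}
\end{equation}
for Schr\"odinger maps from $\rr$ to the unit sphere $\Sp^2 \subset \R^3$.
Smooth solutions that decay to a point $Q \in \Sp^2$ conserve the energy and the mass,
\[
E(\varphi) := \frac12 \int_\rr |\nabla \varphi|^2 \, dx,
\qquad
M(\varphi) := \int_\rr |\varphi - Q|^2 \, dx .
\]
The scaling $\varphi(t, x) \to \varphi(\mu^2 t, \mu x)$ preserves the equation, the energy, and
the spacetime norm $\nrm{\nabla \varphi}_{L^4_{t,x}}$.

Bejenaru, Ionescu, Kenig, and Tataru \cite{BIKT} proved global regularity for data of small
energy. Smith \cite{Sm10} treated energy-dispersed data of any energy below $4\pi$, the least
energy of a nonconstant harmonic map, under an a priori $\ell^2 L^4$ bound on $\nabla \varphi$.
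Each of these two hypotheses has since been removed in the presence of the other. Dodson and
Smith \cite{DoSm}, using the bilinear estimates of Dodson \cite{Do12}, showed that the
$\ell^2 L^4$ norm alone controls continuation below $4 \pi$. A version of this criterion in terms
of ambient fields is given in the recent preprint of Chung and Han \cite{ChHa}. For dispersed data
the $L^4$ hypothesis is removed in \cite{Sm11}; see also \cite{Do17}. Dodson and Marzuola
\cite{DoMa} extend that result to compact K\"ahler targets with a streamlined argument, which uses
\cite{DoSm} as an input.

The arguments of \cite{BIKT, Sm10, Sm11, Do12, DoSm, DoMa, ChHa} all extend the solution by the
harmonic map heat flow, as a rule to construct Tao's caloric gauge \cite{Tao04, Sm09}. They then
propagate frequency envelopes and bilinear estimates in the heat variable. Our purpose is to prove
the theorem of \cite{Sm10} without any of this. We also do without lateral Strichartz and maximal
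function spaces. Apart from the local theory, we use only the free $L^4$ Strichartz estimate and
textbook harmonic analysis.

\subsection{Preliminaries}

The symbol $\nabla$ denotes the spatial gradient. A Lebesgue space written without subscripts is a
spacetime space, so that $L^4 = L^4_{t,x}$. Roman indices run over $1, 2$ and are summed when
repeated. Greek indices run over $t, 1, 2$. We write $\psi_x = (\psi_1, \psi_2)$, and similarly for
other fields. For functions of $x$ we put $f^h(x) := f(x - h)$.

Fix a smooth radial function $\eta : \rr \to [0,1]$ equal to $1$ for $|\xi| \leq 1$ and to $0$ for
$|\xi| \geq 2$. For $k \in \Z$, let $P_{\leq k}$ be the spatial Fourier multiplier with symbol
$\eta(2^{-k} \xi)$, and set $P_k := P_{\leq k} - P_{\leq k-1}$ and $P_{>k} := 1 - P_{\leq k}$.

For $\sigma \geq 0$, the space $H^\sigma_Q$ consists of the maps $f : \rr \to \Sp^2$ for which
$\nrm{f}_{H^\sigma_Q} := \nrm{f - Q}_{H^\sigma}$ is finite, and
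$H^\infty_Q := \bigcap_\sigma H^\sigma_Q$. By a \emph{solution} on an interval $I$ we always mean
one in $C(I \to H^\infty_Q)$. We take the following from \cite{SuSuBa, DiWa, Mc}.

\begin{thm}[Local theory] \label{T:Local}
For each $\varphi_0 \in H^\infty_Q$, the problem \eqref{SM} has a unique solution on an interval
$[-T, T]$, where $T > 0$ depends only on an upper bound for $\nrm{\varphi_0}_{H^{25}_Q}$.
\end{thm}

\subsection{Global theory}

The result to be reproved is \cite[Theorem 1.3]{Sm10}.

\begin{thm}[Smith] \label{T:Smith}
Let $\varphi$ solve \eqref{SM} on its maximal interval $I$, with $E(\varphi_0) < 4 \pi$. Suppose that
\begin{equation}
\sup_{k \in \Z} \nrm{P_k \nabla \varphi_0}_{L^2_x} \leq \eps_0,
\qquad
\sum_{k \in \Z} \nrm{P_k \nabla \varphi}_{L^4(I \times \rr)}^2 \leq \eps_0^2 .
\label{SmithHyp}
\end{equation}
If $\eps_0$ is small enough, then $I = \R$, and for $T > 0$ and integers $\sigma \geq 0$ the quantity
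$\sup_{|t| < T} \nrm{\varphi(t)}_{H^\sigma_Q}$ is bounded in terms of $\sigma$, $T$, and
$\nrm{\varphi_0}_{H^\sigma_Q}$. Furthermore, for each integer $\sigma_1 \geq 0$ there is
$\eps_1(\sigma_1) \in (0, \eps_0]$ such that \eqref{SmithHyp} with $\eps_1$ in place of $\eps_0$ implies
\[
\sup_{t \in \R} \nrm{\varphi(t)}_{H^\sigma_Q} \lesssim_\sigma \nrm{\varphi_0}_{H^\sigma_Q},
\qquad 0 \leq \sigma \leq \sigma_1 .
\]
\end{thm}

We prove a stronger statement.

\begin{thm} \label{T:Main}
Let $E_0, \Lambda < \infty$, and let $\varphi$ solve \eqref{SM} on its maximal interval $I$, with
\[
E(\varphi_0) \leq E_0, \qquad \nrm{\nabla \varphi}_{L^4(I \times \rr)} \leq \Lambda .
\]
Then $I = \R$, and for every real $\sigma \geq 0$,
\begin{equation}
\sup_{t \in I} \nrm{\varphi(t) - Q}_{\dot H^\sigma}
\leq C(\sigma, E_0, \Lambda) \nrm{\varphi_0 - Q}_{\dot H^\sigma} .
\label{MainBound}
\end{equation}
\end{thm}

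By the Littlewood--Paley inequality \eqref{LP}, hypothesis \eqref{SmithHyp} with $\eps_0 \leq 1$
bounds $\nrm{\nabla \varphi}_{L^4}$ by an absolute constant. Theorem \ref{T:Smith} therefore follows
on taking $E_0 = 4 \pi$. It holds for all real $\sigma \geq 0$, with $\eps_1 = \eps_0$.
The proof also yields global regularity at small energy (Corollary \ref{C:Small}).
We do not address the unconditional results of \cite{Sm11, Do17, DoMa} for dispersed data.

The argument has three parts.

\textbf{Reduction to a linear estimate.}

In the Coulomb gauge, the derivative $\psi$ of the map solves
\[
(i \partial_t + \Delta + 2i A_x \cdot \nabla) \psi = \cN ,
\]
and $\cN$ is a product of $\psi$ with potentials in $L^2$. On a time interval where
$\nrm{\nabla \varphi}_{L^4}$ is small, we show that the operator on the left obeys the same
$L^{4/3} \to L^4$ estimate as the free operator (Theorem \ref{T:Strichartz}). Theorem \ref{T:Main}
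is deduced from this in \S \ref{S:Main}.

\textbf{A gauge for each direction.}

A vector potential can be recovered from the curvature $F_{12} = O(|\nabla \varphi|^2)$ by using any
fundamental solution $K$ of the divergence operator. The radial one gives the Coulomb gauge. To study
a wave $u$ with frequency near $(1,0)$, we take instead a $K$ supported in a double cone about the
$x_2$-axis, transverse to the motion of $u$. We can then arrange that $|K| = \partial_1 \beta$ for a
\emph{bounded} function $\beta$ with $|\nabla \beta| \leq 2 \partial_1 \beta$.

\textbf{Controlling the magnetic term.}

Let $\rho$ be the energy density of the low frequency part of $\varphi$, and put $B = \beta * \rho$.
Up to perturbative errors, the new vector potential is dominated pointwise by $b = \partial_1 B$.
The density $\rho$ travels much more slowly than $u$, so the time derivative of $\int B |u|^2 dx$
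controls $\int b |u|^2 dx$. This handles the magnetic term for all low frequencies at once.
The size of the energy affects only the constants. See \S\S \ref{S:Smoothing} and \ref{S:Weight}.

Several ingredients are borrowed. The frame formulation is that of Chang, Shatah, and Uhlenbeck
\cite{ChShUh}, and the Coulomb gauge was used at critical regularity in dimensions $d \geq 4$ in
\cite{BIK}. The use of a localized mass identity for the magnetic operator is taken from
\cite[\S 5]{Sm10}, where the weight is the indicator of a half-space. Our $\int B |u|^2 dx$ is an
interaction functional of the kind studied in \cite{PlVe, CoGrTz, IfTa}, and $B$ is an escape function
in the spirit of Doi \cite{Doi}. Deducing Strichartz estimates from smoothing estimates for the free
and perturbed flows follows \cite{RoSc}, and \cite{DoMa} also obtains $L^4$ bounds by pairing with
free waves. Cone-supported right inverses of the divergence are variants of Bogovskii's operator
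\cite{Bo}; see \cite{OhTa, MaTa}. Gauge changes that depend on the direction of the frequency appear in
\cite{RoTa}. What appears to be new is the matching of the gauge to the weight through
$|K| = \partial_1 \beta$, and the use of the linearly mollified map to define $\rho$.

\section{Gauge field equations} \label{S:Gauge}

From now on $J = [t_0, t_1]$ is a compact interval, and spacetime norms are taken over $J \times \rr$.
We consider solutions on $J$ that satisfy
\begin{equation}
E(\varphi) \leq E_0, \qquad \nrm{\nabla \varphi}_{L^4} \leq \eps \leq 1 .
\label{H}
\end{equation}
Implicit constants may depend on $E_0$, but not on $J$, $\eps$, or the solution.
An \emph{absolute} constant depends on no parameter.

We call a function on $J \times \rr$ \emph{regular} if it and all its spacetime derivatives lie in
$L^\infty_t L^2_x$. By \eqref{SM}, $\varphi - Q$ is regular. A product of two regular functions lies in
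$L^\infty_t(L^1_x \cap L^\infty_x)$, as do its derivatives. This justifies the convolutions and
integrations by parts below.

\subsection{Derivative equations}

Since $J \times \rr$ is contractible, there is a smooth orthonormal frame $(v, w)$ of
$T_\varphi \Sp^2$ with $v \times w = \varphi$. Put
\[
\e := v + i w, \qquad
\psi_\alpha := \e \cdot \partial_\alpha \varphi, \qquad
A_\alpha := w \cdot \partial_\alpha v, \qquad
D_\alpha := \partial_\alpha + i A_\alpha .
\]
Then $|\psi_x| = |\nabla \varphi|$ and
\begin{equation}
\partial_\alpha \varphi = \Re(\psi_\alpha \bar{\e}), \qquad
\partial_\alpha \e = - i A_\alpha \e - \psi_\alpha \varphi .
\label{Frame}
\end{equation}
Equality of mixed partial derivatives gives $D_\alpha \psi_\beta = D_\beta \psi_\alpha$ and
\begin{equation}
\partial_\alpha A_\beta - \partial_\beta A_\alpha = F_{\alpha \beta}
:= \Im(\psi_\alpha \bar\psi_\beta)
= - \varphi \cdot (\partial_\alpha \varphi \times \partial_\beta \varphi) .
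\label{Curv}
\end{equation}
Equation \eqref{SM} reads $\psi_t = i D_\ell \psi_\ell$. Applying $D_m$ and using
$[D_m, D_\ell] = i F_{m \ell}$, we get
\begin{equation}
(i D_t + D_\ell D_\ell) \psi_m = - i F_{m \ell} \psi_\ell .
\label{CovNLS}
\end{equation}
Inserting \eqref{SM} in \eqref{Curv} shows that
\begin{equation}
F_{j t} = - \partial_j \varphi \cdot \Delta \varphi = - \partial_\ell \cT_{j \ell},
\qquad
\cT_{j \ell} := \Re(\psi_j \bar\psi_\ell) - \tfrac12 \delta_{j \ell} |\psi_x|^2 .
\label{Stress}
\end{equation}
Replacing $\e$ by $e^{-i \theta} \e$ replaces $A_\alpha$ by $A_\alpha + \partial_\alpha \theta$, and
changes neither $F$ nor $\cT$. By the Poincar\'e lemma, every smooth real one-form satisfying
\eqref{Curv} is the connection form of some frame.

\subsection{A family of gauges}

Let $K$ be smooth on $\rr \setminus \{0\}$ and homogeneous of degree $-1$. Its Fourier transform has
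the same two properties. The Hardy--Littlewood--Sobolev inequality and Plancherel's theorem give
\begin{equation}
\nrm{K * g}_{L^4_x} \lesssim_K \nrm{g}_{L^{4/3}_x}, \qquad
\nrm{K * \nabla g}_{L^2_x} \lesssim_K \nrm{g}_{L^2_x} .
\label{Kernel}
\end{equation}
Also, convolution with $K$ maps $L^1_x \cap L^\infty_x$ to $L^q_x$ for $2 < q \leq \infty$.

Given a real $\kappa \in C^\infty(\Sp^1)$ with $\int_{\Sp^1} \kappa = 1$, define
\[
K^\kappa(x) := \kappa\Big(\frac{x}{|x|}\Big) \frac{x}{|x|^2},
\qquad
A^\kappa_\alpha := K^\kappa_j * F_{j \alpha} .
\]
By \eqref{Stress}, this means
\begin{equation}
A^\kappa_x = (-K^\kappa_2, K^\kappa_1) * F_{12}, \qquad
A^\kappa_t = - K^\kappa_j * \partial_\ell \cT_{j \ell} .
\label{Aformula}
\end{equation}

\begin{lem} \label{L:Gauge}
The form $A^\kappa$ satisfies \eqref{Curv}, and is bounded together with all its derivatives.
Under \eqref{H},
\begin{equation}
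\nrm{A^\kappa_x}_{L^4} \lesssim_\kappa \eps, \qquad
\nrm{\nabla A^\kappa_x}_{L^2} + \nrm{A^\kappa_t}_{L^2} \lesssim_\kappa \eps^2 .
\label{Abounds}
\end{equation}
\end{lem}

\begin{proof}
Integration in polar coordinates shows that $\dv K^\kappa$ is the Dirac mass at the origin.
Since $F$ is closed,
\[
\partial_\alpha A^\kappa_\beta - \partial_\beta A^\kappa_\alpha
= K^\kappa_j * (\partial_\alpha F_{j \beta} - \partial_\beta F_{j \alpha})
= K^\kappa_j * \partial_j F_{\alpha \beta} = F_{\alpha \beta} .
\]
Boundedness holds because $F$ and its derivatives lie in $L^\infty_t(L^1_x \cap L^\infty_x)$.
Finally, $F_{12}$ and $\cT$ are $O(|\nabla \varphi|^2)$, so they have size $O(\eps^2)$ in $L^2$ and
$O(\eps)$ in $L^4_t L^{4/3}_x$. Now apply \eqref{Kernel} to \eqref{Aformula}.
\end{proof}

Only two choices of $\kappa$ will occur. The constant $\kappa = 1/(2\pi)$ gives the
\emph{Coulomb gauge}, and from here on $A$, $\e$, and $\psi$ refer to it. In this case the first
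formula in \eqref{Aformula} produces a divergence-free field whatever $F_{12}$ is. With the notation
\[
L_a := i \partial_t + \Delta + 2 i a_x \cdot \nabla ,
\]
equation \eqref{CovNLS} becomes
\begin{equation}
L_A \psi_m = \cN_m := (A_t + |A_x|^2) \psi_m - i F_{m \ell} \psi_\ell .
\label{NLS}
\end{equation}
By \eqref{Frame} and induction, all derivatives of $\e$ are bounded. Hence $\psi_\alpha$ is regular.

\section{Function spaces and basic estimates} \label{S:Spaces}

\subsection{Definitions}

Waves will be measured in $S$ and perturbative potentials in $\cV$, where
\[
S := L^\infty_t L^2_x \cap L^4, \qquad
\cV := L^2 + L^{4/3}_t L^4_x + L^1_t L^\infty_x .
\]
H\"older's inequality gives
\begin{equation}
\nrm{r u y}_{L^1} \leq \nrm{r}_\cV \nrm{u}_S \nrm{y}_S .
\label{Holder}
\end{equation}
The free Strichartz estimate \cite[Theorem 2.3]{TaoBook} states that, for regular $u$ and $t_* \in J$,
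\begin{equation}
\nrm{u}_S \lesssim \nrm{u(t_*)}_{L^2_x} + \nrm{(i \partial_t + \Delta) u}_{L^{4/3}} .
\label{Free}
\end{equation}
The Littlewood--Paley theorem and Minkowski's inequality give, on any time interval,
\begin{equation}
\nrm{u}_{L^4}^2 \lesssim \sum_k \nrm{P_k u}_{L^4}^2, \qquad
\sum_k \nrm{P_k f}_{L^{4/3}}^2 \lesssim \nrm{f}_{L^{4/3}}^2 .
\label{LP}
\end{equation}
We use freely the bound $\nrm{f - f^h}_{L^p_x} \leq |h| \nrm{\nabla f}_{L^p_x}$ and its consequence
$\nrm{P_{>k} f}_{L^p_x} \lesssim 2^{-k} \nrm{\nabla f}_{L^p_x}$.

For $s > 0$ and $f \in L^4_x$, set
\[
|f|_s^2 := \sum_k 2^{2sk} \nrm{P_k f}_{L^2_x}^2 \sim_s \sum_k 2^{2sk} \nrm{P_{>k} f}_{L^2_x}^2,
\qquad
[f] := \sup_k 2^{-k} \nrm{P_{\leq k} f}_{L^\infty_x} .
\]
If also $f \in L^2_x$, then $|f|_s \sim_s \nrm{f}_{\dot H^s}$, and
$[f] \lesssim \nrm{f}_{L^2_x}$ by Bernstein's inequality.

\subsection{Elementary estimates}

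\begin{lem}[Commutators] \label{L:Comm}
Let $a$ be a smooth, bounded, divergence-free spatial vector field, and let $u$ be regular.
Let $P$ be the multiplier with symbol $m(2^{-k} \xi)$, where $m \in C_c^\infty(\rr)$. Then
\begin{equation}
\nrm{[a \cdot \nabla, P] u}_{L^{4/3}} \lesssim_m \nrm{\nabla a}_{L^2} \nrm{u}_{L^4} .
\label{Comm1}
\end{equation}
If $m$ is supported in $\{ 1/2 \leq |\xi| \leq 2 \}$, then for every $j \in \Z$,
\begin{equation}
\nrm{[a \cdot \nabla, P] P_j u}_{L^{4/3}}
\lesssim_m 2^{-|j - k|} \nrm{\nabla a}_{L^2} \nrm{P_j u}_{L^4} .
\label{Comm2}
\end{equation}
\end{lem}

\begin{proof}
Let $p$ be the convolution kernel of $P$. Since $a \cdot \nabla u = \dv(a u)$,
\[
[a \cdot \nabla, P] u = \int \nabla p(h) \cdot (a - a^h) \, u^h \, dh .
\]
This gives \eqref{Comm1}, as $\int |h| |\nabla p(h)| \, dh$ does not depend on $k$.
For \eqref{Comm2} we may therefore assume $|j - k| \geq 5$. Put $a' := P_{> \max(j,k) - 4} a$.
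By Fourier supports,
\[
[a \cdot \nabla, P] P_j u = - P(a' \cdot \nabla P_j u) = - P \dv(a' P_j u) .
\]
In one of these two expressions the derivative costs $2^{\min(j,k)}$, while
$\nrm{a'}_{L^2} \lesssim 2^{-\max(j,k)} \nrm{\nabla a}_{L^2}$.
\end{proof}

\begin{lem}[Bernstein's inequality up to a divergence] \label{L:Bern}
There is an absolute constant $C_1$ such that every regular, possibly vector-valued, $f$ with Fourier
support in $\{ |\xi| \leq \lambda \}$ satisfies a pointwise bound
\[
|\nabla f|^2 \leq C_1 \lambda^2 |f|^2 + \dv Y,
\qquad \nrm{Y}_{L^2} \lesssim \lambda \nrm{f}_{L^4}^2 .
\]
The field $Y$ and its derivatives lie in $L^\infty_t(L^1_x \cap L^\infty_x)$.
\end{lem}

\begin{proof}
We have $f = p * f$, where $p$ is the kernel of the multiplier $\eta(\xi / \lambda)$. Write
$|\nabla p| = C_1^{1/2} \lambda \omega$, where $\omega$ is a probability density. Then $C_1$ is
absolute and $\int |h| \omega(h) \, dh \lesssim \lambda^{-1}$. By Cauchy--Schwarz,
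$|\nabla f|^2 \leq C_1 \lambda^2 \, \omega * |f|^2$. It remains to observe that
\[
\omega * |f|^2 = |f|^2 - \dv \int_0^1 \int \omega(h) \, h \, |f^{\tau h}|^2 \, dh \, d\tau .
\qedhere
\]
\end{proof}

\begin{lem}[Products] \label{L:Prod}
Let $g$ be smooth and bounded on $\rr$, and let $f, \nabla g \in L^4_x$. For $s > 0$ and all integers
$n \geq 4$,
\[
|g f|_s \lesssim_s 2^{ns} \nrm{g}_{L^\infty_x} |f|_s + 2^{-n} [f] \, |\nabla g|_s .
\]
\end{lem}

\begin{proof}
By Fourier supports, $P_k(gf) = P_k(g \, P_{>k-n} f) + P_k(P_{>k-4} g \, P_{\leq k-n} f)$. Hence
\[
\nrm{P_k(gf)}_{L^2_x} \lesssim \nrm{g}_{L^\infty_x} \nrm{P_{>k-n} f}_{L^2_x}
+ 2^{-n} [f] \sum_{j > k-4} 2^{k-j} \nrm{P_j \nabla g}_{L^2_x} .
\]
Multiply by $2^{sk}$ and take $\ell^2$ norms.
\end{proof}

\section{Proof of Theorem \ref{T:Main}} \label{S:Main}

The following linear estimate is proved in \S\S \ref{S:Smoothing} and \ref{S:Weight}, which do not use
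anything else from the present section.

\begin{thm}[Magnetic Strichartz estimate] \label{T:Strichartz}
Let $\varphi$ and $\tilde\varphi$ be solutions on $J$ satisfying \eqref{H}, with Coulomb connection
forms $A$ and $\tilde A$. Put $a := \frac12 (A + \tilde A)$. If $\eps$ is small enough in terms of
$E_0$, then every regular $u$ satisfies
\begin{equation}
\nrm{u}_S \lesssim \nrm{u(t_0)}_{L^2_x} + \nrm{L_a u}_{L^{4/3}} .
\label{MagStr}
\end{equation}
\end{thm}

The case $\tilde\varphi = \varphi$ suffices for global existence and for \eqref{MainBound} with
$\sigma \geq 1$. The second solution is needed only for $0 < \sigma < 1$.

\subsection{Controlling the derivative fields}

\begin{prop} \label{P:High}
Let $s > 0$, and assume \eqref{H} with $\eps$ small enough in terms of $E_0$ and $s$. Then
$|\psi_x(t)|_s \lesssim_s |\psi_x(t_0)|_s$ for all $t \in J$.
\end{prop}

\begin{proof}
Put $\gamma_k := \nrm{P_{>k} \psi_x}_S$. By \eqref{NLS},
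\begin{equation}
L_A P_{>k} \psi_m = P_{>k} \cN_m - 2i [A_x \cdot \nabla, P_{\leq k}] \psi_m .
\label{Tail}
\end{equation}
Let $\psi_x' := P_{\leq k-4} \psi_x$. Define $F'_{m \ell} := \Im(\psi_m' \bar\psi_\ell')$, and define
$\cT'$, $A'$, $\cN'$ from $\psi_x'$ by the formulas in \eqref{Stress}, \eqref{Aformula}, \eqref{NLS}.
The primed version of the right side of \eqref{Tail} vanishes, because all products in it have
frequency at most $5 \cdot 2^{k-3} < 2^k$.

The primed fields obey \eqref{Abounds}, by the same proof. Moreover,
$\nrm{\psi_x - \psi_x'}_{L^4} \leq \gamma_{k-4}$, so H\"older's inequality and \eqref{Kernel} give
\begin{gather*}
\nrm{A_x - A_x'}_{L^4} \lesssim \gamma_{k-4}, \\
\nrm{F_{12} - F_{12}'}_{L^2} + \nrm{A_t - A_t'}_{L^2} + \nrm{\nabla(A_x - A_x')}_{L^2}
\lesssim \eps \gamma_{k-4} .
\end{gather*}
Subtract the primed version from \eqref{Tail}, changing one factor at a time. By H\"older's inequality
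and \eqref{Comm1}, $\nrm{L_A P_{>k} \psi_x}_{L^{4/3}} \lesssim \eps^2 \gamma_{k-4}$.
Theorem \ref{T:Strichartz} now yields
\[
\gamma_k \lesssim \nrm{P_{>k} \psi_x(t_0)}_{L^2_x} + \eps^2 \gamma_{k-4} .
\]
The sequence $2^{sk} \gamma_k$ lies in $\ell^2$, since $\psi_x$ is regular and $s > 0$.
Multiply by $2^{sk}$ and take $\ell^2$ norms. The last term is absorbed when $2^{4s} \eps^2$ is small.
\end{proof}

\subsection{Returning to the map}

\begin{lem} \label{L:Degauge}
Let $s > 0$ and $E(\varphi) \leq E_0$. At each time, $|\psi_x|_s \sim_s |\nabla \varphi|_s$.
\end{lem}

\begin{proof}
Since $|\hat A_x(\xi)| \lesssim |\xi|^{-1} |\hat F_{12}(\xi)|$ and $\nrm{F_{12}}_{L^1_x} \lesssim 1$, we
have $[A_x] \lesssim 1$. Also $[\psi_x] + [\nabla \varphi] \lesssim 1$. With $F'$ as in the last proof
we have $P_k F_{12}' = 0$, and so
\[
\nrm{P_k A_x}_{L^2_x} \lesssim \nrm{F_{12} - F_{12}'}_{L^1_x}
\lesssim \nrm{P_{>k-4} \psi_x}_{L^2_x} .
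\]
Thus $|A_x|_s \lesssim_s |\psi_x|_s$.

Next we check that $|\nabla \e|_s$ is finite. In \eqref{Frame}, the term $\psi_x \varphi$ lies in every
$H^\sigma$. The gradient of $A_x \e$ is a sum of terms of the form $(\nabla A_x) \e$, $A_x A_x \e$, and
$A_x \psi_x \varphi$. Here $A_x \in L^q_x$ for $q > 2$, and $\nabla A_x$ consists of double Riesz
transforms of $F_{12}$. Hence $\nabla(A_x \e)$ lies in every $H^\sigma$ and in $L^p_x$ for
$1 < p \leq 2$. By Bernstein's inequality, $\nrm{P_k(A_x \e)}_{L^2_x}$ decays rapidly as
$k \to \infty$ and is $O(2^{-2k(1 - 1/p)})$ as $k \to -\infty$. Taking $p$ close to $1$ gives
finiteness.

Now apply Lemma \ref{L:Prod} to the two identities \eqref{Frame} and to
$\psi_j = \e \cdot \partial_j \varphi$. For all $n \geq 4$ we obtain
\begin{align*}
|\nabla \varphi|_s + |\nabla \e|_s
&\lesssim_s 2^{ns} |\psi_x|_s + 2^{-n} \big( |\nabla \varphi|_s + |\nabla \e|_s \big), \\
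|\psi_x|_s &\lesssim_s 2^{ns} |\nabla \varphi|_s + 2^{-n} |\nabla \e|_s .
\end{align*}
With $n$ large, the first line gives $|\nabla \varphi|_s + |\nabla \e|_s \lesssim_s |\psi_x|_s$.
Inserting this in the second line, with a new large $n$, gives
$|\psi_x|_s \lesssim_s |\nabla \varphi|_s$.
\end{proof}

\subsection{Differences of solutions}

For regularity below the energy level we compare a solution with its translates. The comparison uses
the classical spinor description of maps into $\Sp^2$.

\begin{prop} \label{P:Diff}
Let $\varphi, \tilde\varphi \in C(J \to H^\infty_Q)$ be solutions satisfying \eqref{H}, with $\eps$
small enough in terms of $E_0$. Then
\[
\nrm{\varphi - \tilde\varphi}_{L^\infty_t L^2_x}
\lesssim \nrm{\varphi(t_0) - \tilde\varphi(t_0)}_{L^2_x} .
\]
\end{prop}

\begin{proof}
Let $R \in SO(3)$ have columns $v, w, \varphi$. By \eqref{Frame},
$R^{-1} (\partial_\alpha R) y = \varpi_\alpha \times y$ for $y \in \R^3$, where
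$\varpi_\alpha = (-\Im \psi_\alpha, \Re \psi_\alpha, A_\alpha)$.
Let $\tau = (\tau_1, \tau_2, \tau_3)$ be the Pauli matrices. Lift $R$ to a smooth map
$U : J \times \rr \to SU(2)$ with $U (y \cdot \tau) U^* = (R y) \cdot \tau$. Then
\[
U^{-1} \partial_\alpha U = - \frac{i}{2} \varpi_\alpha \cdot \tau
= \frac12 \begin{pmatrix} - i A_\alpha & - \bar\psi_\alpha \\ \psi_\alpha & i A_\alpha \end{pmatrix} .
\]
The columns $z$ and $z^\perp = (-\bar z_2, \bar z_1)$ of $U$ therefore satisfy
$2 z z^* = 1 + \varphi \cdot \tau$ and
\[
\cD_\alpha z := (\partial_\alpha + \tfrac{i}{2} A_\alpha) z = \tfrac12 \psi_\alpha z^\perp,
\qquad
(\partial_\alpha - \tfrac{i}{2} A_\alpha) z^\perp = - \tfrac12 \bar\psi_\alpha z .
\]
Since $\psi_t = i D_\ell \psi_\ell$, it follows that
\begin{equation}
(i \cD_t + \cD_\ell \cD_\ell) z
= \tfrac12 (i \psi_t + D_\ell \psi_\ell) z^\perp - \tfrac14 |\psi_x|^2 z
= - \tfrac14 |\psi_x|^2 z .
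\label{Spinor}
\end{equation}

Define $\tilde z$ in the same way and set $u := \det(z, \tilde z)$. Then
\[
|u|^2 = 1 - |z^* \tilde z|^2 = \tfrac12 (1 - \varphi \cdot \tilde\varphi)
= \tfrac14 |\varphi - \tilde\varphi|^2 .
\]
In particular $u \in L^\infty_t L^2_x$. The Leibniz rule
\[
(\partial_\alpha + i a_\alpha) u = \det(\cD_\alpha z, \tilde z) + \det(z, \tilde\cD_\alpha \tilde z)
\]
shows, by induction, that $u$ is regular. Combined with \eqref{Spinor} and
$\det(z^\perp, \tilde z^\perp) = \bar u$, it also gives
\[
L_a u = \big( a_t + |a_x|^2 - \tfrac14 |\psi_x|^2 - \tfrac14 |\tilde\psi_x|^2 \big) u
+ \tfrac12 \psi_\ell \tilde\psi_\ell \bar u .
\]
By \eqref{Abounds}, $\nrm{L_a u}_{L^{4/3}} \lesssim \eps^2 \nrm{u}_{L^4}$. For small $\eps$,
Theorem \ref{T:Strichartz} gives $\nrm{u}_S \lesssim \nrm{u(t_0)}_{L^2_x}$.
\end{proof}

\subsection{Closing the argument}

\begin{proof}[Proof of Theorem \ref{T:Main}]
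The symmetry $\varphi(t, x) \to - \varphi(-t, x)$ lets us restrict to $t \geq 0$.
For $\sigma = 0$ and $\sigma = 1$, \eqref{MainBound} follows from conservation of mass and energy.
For other $\sigma$, fix a small $\eps = \eps(E_0, \sigma)$. Any interval $[0, t] \subset I$ splits into
at most $1 + (\Lambda / \eps)^4$ intervals $J$ on which \eqref{H} holds. It is thus enough to show on
each of them that
\[
\nrm{\varphi(t_1) - Q}_{\dot H^\sigma} \lesssim_\sigma \nrm{\varphi(t_0) - Q}_{\dot H^\sigma} .
\]
For $\sigma > 1$ this follows from Proposition \ref{P:High} and Lemma \ref{L:Degauge} with
$s = \sigma - 1$. For $0 < \sigma < 1$ it follows from Proposition \ref{P:Diff} with
$\tilde\varphi = \varphi^h$, because
\[
\nrm{\varphi - Q}_{\dot H^\sigma}^2
= c_\sigma \int_\rr \nrm{\varphi - \varphi^h}_{L^2_x}^2 \frac{dh}{|h|^{2 + 2 \sigma}} .
\]
This proves \eqref{MainBound}. In particular $\nrm{\varphi(t)}_{H^{25}_Q}$ is bounded on $I$, and so
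$I = \R$ by Theorem \ref{T:Local}.
\end{proof}

We also recover the two-dimensional global regularity theorem of \cite{BIKT}.

\begin{cor} \label{C:Small}
If $\varphi_0 \in H^\infty_Q$ has sufficiently small energy, then the solution is global and obeys
\eqref{MainBound} for all $\sigma \geq 0$, with a constant depending only on $\sigma$.
\end{cor}

\begin{proof}
Take $E_0 = 1$ and a small absolute $\eps$. If \eqref{H} holds on $[0, t_1]$, then \eqref{NLS},
\eqref{Abounds}, and \eqref{MagStr} give
$\nrm{\psi_x}_{L^4} \lesssim \nrm{\nabla \varphi_0}_{L^2_x} + \eps^2 \nrm{\psi_x}_{L^4}$.
For small energy this improves \eqref{H} to $\nrm{\nabla \varphi}_{L^4} \leq \eps / 2$.
By continuity in $t_1$ and time reversal, Theorem \ref{T:Main} applies with $\Lambda = 1$.
\end{proof}

\section{Local smoothing and Strichartz} \label{S:Smoothing}

In this section we deduce Theorem \ref{T:Strichartz} from the next proposition, whose proof occupies
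\S \ref{S:Weight}.

\begin{prop}[The weight] \label{P:Weight}
There exist a fixed $\kappa \in C^\infty(\Sp^1)$ of integral one and an absolute constant $C_0$ with
the following property. Let $0 < \lambda \leq 1$, and let $\varphi$ be a solution satisfying \eqref{H}.
Then there are a function $r \geq 0$ and a smooth real function $B$ with bounded derivatives such that,
writing $b := \partial_1 B$,
\begin{gather}
|\nabla B| \leq 2 b, \qquad
|\partial_t B| \leq C_0 \lambda b + r, \qquad
|A^\kappa_x| \leq C_0 b + r,
\label{W1} \\
\nrm{B}_{L^\infty} \lesssim 1, \qquad
\nrm{b}_{L^4} + \nrm{\nabla b}_{L^2} + \nrm{r}_\cV \lesssim_\lambda \eps .
\label{W2}
\end{gather}
\end{prop}

Let $\varphi$, $\tilde\varphi$, and $a$ be as in Theorem \ref{T:Strichartz}, and put
$a^\kappa := \frac12 (A^\kappa + \tilde A^\kappa)$. In this section $B$ and $r$ denote the sums of the
functions that Proposition \ref{P:Weight} assigns to $\varphi$ and to $\tilde\varphi$. They satisfy
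\eqref{W1} and \eqref{W2} with $a^\kappa$ in place of $A^\kappa$.

Let $c = a$ or $c = 0$. Since $c_x$ is real and divergence-free, a regular solution of $L_c u = f$
satisfies
\begin{equation}
\partial_t |u|^2 + 2 \dv \big( \Im(\bar u \nabla u) + c_x |u|^2 \big) = 2 \Im(\bar u f) .
\label{MassLaw}
\end{equation}
Integration gives
\begin{equation}
\nrm{u}_{L^\infty_t L^2_x}^2 \leq \nrm{u(t_0)}_{L^2_x}^2 + 2 \nrm{u}_{L^4} \nrm{f}_{L^{4/3}} .
\label{Mass}
\end{equation}

\subsection{Waves with one direction}

\begin{lem}[Local smoothing] \label{L:Smoothing}
Fix $\lambda := (C_0 + 2 + 2 C_1)^{-1}$. Let $c = a$ or $c = 0$, and let $u$ be a regular solution of
$L_c u = f$ with Fourier support in $\{ |\xi - (1,0)| \leq \lambda \}$. Then
\[
\iint b \, (|u|^2 + |\nabla u|^2) \, dx \, dt
\lesssim \nrm{u}_{L^\infty_t L^2_x}^2 + \eps \nrm{u}_S^2 + \nrm{u}_{L^4} \nrm{f}_{L^{4/3}} .
\]
\end{lem}

\begin{proof}
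Let $\cI := \iint b |u|^2 \, dx \, dt$, which is finite, and write $u = e^{i x_1} g$.
Apply Lemma \ref{L:Bern} to $g$, multiply by $b \geq 0$, and integrate by parts. By the bound on
$\nabla b$ in \eqref{W2},
\begin{equation}
\iint b |\nabla g|^2 \, dx \, dt \leq C_1 \lambda^2 \cI + O(\eps \nrm{u}_S^2) .
\label{gradg}
\end{equation}
Since $\Im(\bar u \nabla u) = (|u|^2, 0) + \Im(\bar g \nabla g)$, identity \eqref{MassLaw} gives
\begin{equation}
\begin{split}
\frac{d}{dt} \int B |u|^2 dx = \int \Big( & 2 b |u|^2 + (\partial_t B) |u|^2
+ 2 \nabla B \cdot \Im(\bar g \nabla g) \\
& + 2 (c_x \cdot \nabla B) |u|^2 + 2 B \Im(\bar u f) \Big) dx .
\end{split}
\label{Virial}
\end{equation}
Integrate over $J$. The left side contributes $O(\nrm{u}_{L^\infty_t L^2_x}^2)$, and the first term on
the right contributes $2 \cI$. By \eqref{W1} and \eqref{Holder}, the second contributes at most
$C_0 \lambda \cI + O(\eps \nrm{u}_S^2)$ in absolute value. The third is bounded pointwise by
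\[
4 b |g| |\nabla g| \leq 2 \lambda b |u|^2 + 2 \lambda^{-1} b |\nabla g|^2 ,
\]
so by \eqref{gradg} it contributes at most $(2 + 2 C_1) \lambda \cI + O(\eps \nrm{u}_S^2)$.
The last two contribute
\[
O \big( \nrm{c_x}_{L^4} \nrm{b}_{L^4} \nrm{u}_{L^4}^2 + \nrm{u}_{L^4} \nrm{f}_{L^{4/3}} \big) .
\]
By the choice of $\lambda$, the multiples of $\cI$ in these errors add up to $\cI$, and can be absorbed.
This proves the bound for $\cI$. The bound for $\nabla u$ follows from
$|\nabla u| \leq |u| + |\nabla g|$ and \eqref{gradg}.
\end{proof}

\begin{lem}[Strichartz estimate in one direction] \label{L:OneDir}
Let $\eps$ be small enough in terms of $E_0$, and let $\xi_0 \neq 0$. If $u$ is regular and has Fourier
support in $\{ |\xi - \xi_0| \leq \lambda |\xi_0| / 2 \}$, then
\[
\nrm{u}_{L^4} \lesssim \nrm{u(t_0)}_{L^2_x} + \nrm{L_a u}_{L^{4/3}} .
\]
\end{lem}

\begin{proof}
Rotations and parabolic rescalings preserve \eqref{SM}, \eqref{H}, the Coulomb gauge, and the claimed
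estimate. So we may assume that $\xi_0 = (1, 0)$. Bernstein's inequality then gives
$\nrm{\nabla u}_S + \nrm{u}_{L^\infty} \lesssim \nrm{u}_S$. Put $f := L_a u$.

The forms $a^\kappa$ and $a$ have the same curvature, so
$a^\kappa_\alpha - a_\alpha = \partial_\alpha \theta$ for a smooth real $\theta$. The function
$u_\theta := e^{-i \theta} u$ is regular and solves
\begin{equation}
(i \partial_t + \Delta) u_\theta = e^{-i \theta} \big( f + V u - 2 i a^\kappa_x \cdot \nabla u \big),
\qquad V := \partial_t \theta - i \Delta \theta - |\nabla \theta|^2 .
\label{Regauged}
\end{equation}
By \eqref{Abounds}, $\nrm{\nabla \theta}_{L^4} + \nrm{V}_{L^2} \lesssim \eps$.

Let $\Pi$ be a multiplier with a smooth real symbol that is supported in
$\{ |\xi - \xi_0| \leq \lambda \}$ and equals $1$ on $\{ |\xi - \xi_0| \leq \lambda / 2 \}$.
Let $p$ be its kernel. Since $\Pi u = u$,
\[
u_\theta - \Pi u_\theta = \int p(h) \big( e^{-i \theta} - e^{-i \theta^h} \big) u^h \, dh ,
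\]
and hence
\begin{equation}
\nrm{u_\theta - \Pi u_\theta}_{L^4} \lesssim \nrm{\nabla \theta}_{L^4} \nrm{u}_{L^\infty}
\lesssim \eps \nrm{u}_S .
\label{Leak}
\end{equation}

We estimate $\Pi u_\theta$ by duality. Let $g \in C_c^\infty((t_0, t_1) \times \rr)$ satisfy
$\nrm{g}_{L^{4/3}} \leq 1$, and let $y$ solve
\[
(i \partial_t + \Delta) y = \Pi g, \qquad y(t_1) = 0 .
\]
Then $\nrm{y}_S \lesssim 1$ by \eqref{Free}, and so $\iint b |y|^2 \lesssim 1$ by
Lemma \ref{L:Smoothing} with $c = 0$. Integrate by parts, and use \eqref{Regauged}, the bound
$|a^\kappa_x| \leq C_0 b + r$, and \eqref{Holder}:
\begin{align*}
\Big| \iint \Pi u_\theta \, \bar g \Big|
&\leq \nrm{u(t_0)}_{L^2_x} \nrm{y(t_0)}_{L^2_x}
+ \iint \big( |f| + |V u| + 2 (C_0 b + r) |\nabla u| \big) |y| \\
&\lesssim \nrm{u(t_0)}_{L^2_x} + \nrm{f}_{L^{4/3}} + \eps \nrm{u}_S
+ \Big( \iint b |\nabla u|^2 \Big)^{1/2} .
\end{align*}
Take the supremum over $g$, and recall that $|u_\theta| = |u|$. Together with \eqref{Leak},
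Lemma \ref{L:Smoothing} for $c = a$, and \eqref{Mass}, this gives
\[
\nrm{u}_S \lesssim \nrm{u(t_0)}_{L^2_x} + \nrm{f}_{L^{4/3}} + \eps^{1/2} \nrm{u}_S
+ \nrm{u}_S^{1/2} \nrm{f}_{L^{4/3}}^{1/2} .
\]
For small $\eps$, the lemma follows by Young's inequality.
\end{proof}

\subsection{Summation}

\begin{proof}[Proof of Theorem \ref{T:Strichartz}]
Split the symbol of $P_0$ into finitely many smooth pieces $m_\nu$, each supported in
$\{ 1/2 \leq |\xi| \leq 2 \}$ and in a ball of the kind allowed in Lemma \ref{L:OneDir}.
Let $P_{k, \nu}$ have symbol $m_\nu(2^{-k} \xi)$, and put $f := L_a u$. Then
\[
L_a P_{k, \nu} u = P_{k, \nu} f + 2i \sum_j [a_x \cdot \nabla, P_{k, \nu}] P_j u .
\]
Apply Lemma \ref{L:OneDir}, \eqref{Comm2}, and \eqref{Abounds}, and sum in $\nu$:
\[
\nrm{P_k u}_{L^4} \lesssim
\sum_{|j - k| \leq 1} \big( \nrm{P_j u(t_0)}_{L^2_x} + \nrm{P_j f}_{L^{4/3}} \big)
+ \eps^2 \sum_j 2^{-|j-k|} \nrm{P_j u}_{L^4} .
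\]
The sequence $\nrm{P_k u}_{L^4}$ lies in $\ell^2$ by Bernstein's inequality, since $u$ is regular and
$J$ is compact. Take $\ell^2$ norms and absorb the last term. By \eqref{LP} we obtain the $L^4$ part of
\eqref{MagStr}, and \eqref{Mass} supplies the rest.
\end{proof}

\section{The weight} \label{S:Weight}

It remains to prove Proposition \ref{P:Weight}. Let $\varphi$ satisfy \eqref{H}, and let
$\lambda \in (0, 1]$ again be arbitrary. In this section implicit constants may depend on $\lambda$,
while $C$ denotes absolute constants.

\subsection{The low frequency energy density}

Let $\chi$ be the kernel of the multiplier $\eta(2 \xi / \lambda)$. It is a real Schwartz function with
$\int \chi = 1$ and $\nrm{\chi}_{L^1_x} \leq C$. Set
\[
\phi := \chi * \varphi, \qquad \rho := |\nabla \phi|^2 .
\]
The map $\phi$ need not stay near the sphere; we use only $|\phi| \leq C$. By \eqref{H},
\begin{equation}
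\nrm{\rho}_{L^\infty_t L^1_x} \lesssim 1, \qquad
\nrm{\rho}_{L^4_t L^{4/3}_x} + \nrm{\rho}_{L^2} + \nrm{\nabla \phi}_{L^4}
+ \nrm{\varphi - \phi}_{L^4} \lesssim \eps .
\label{rho}
\end{equation}

Call a function \emph{negligible} if it has the form $\dv Y + g$, where $Y$, $\nabla Y$, and $g$ lie in
$L^\infty_t(L^1_x \cap L^\infty_x)$ and
\[
\nrm{Y}_{L^2} + \nrm{g}_{L^{4/3}} \lesssim \eps .
\]
If $K$ is as in \eqref{Kernel}, then $K * \dv Y \in L^2$ and $K * g \in L^{4/3}_t L^4_x$. More precisely,
\begin{equation}
\nrm{K * n}_\cV \lesssim_K \eps \qquad \text{for negligible } n .
\label{Negl}
\end{equation}

The first lemma says that $\rho$ dominates the curvature. It rests on the familiar divergence structure
of a Jacobian.

\begin{lem} \label{L:Curv}
We have $F_{12} = G + n_1$, where $|G| \leq C \rho$ and $n_1$ is negligible.
\end{lem}

\begin{proof}
Let $G := - \phi \cdot (\partial_1 \phi \times \partial_2 \phi)$, so that $|G| \leq C \rho$.
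With $d := \varphi - \phi$ and $\Sigma := \frac12 (\varphi + \phi)$,
\[
\partial_1 \varphi \times \partial_2 \varphi - \partial_1 \phi \times \partial_2 \phi
= \partial_1 (d \times \partial_2 \Sigma) - \partial_2 (d \times \partial_1 \Sigma) .
\]
Take the scalar product with $\phi$, and add $d \cdot (\partial_1 \varphi \times \partial_2 \varphi)$.
By \eqref{Curv}, the result is
\[
G - F_{12} = \partial_1 \big( \phi \cdot (d \times \partial_2 \Sigma) \big)
- \partial_2 \big( \phi \cdot (d \times \partial_1 \Sigma) \big)
+ O \big( |d| (|\nabla \varphi| + |\nabla \phi|)^2 \big) .
\]
By \eqref{rho}, the differentiated expressions have size $O(\eps^2)$ in $L^2$, and the last term has
size $O(\eps^3)$ in $L^{4/3}$.
\end{proof}

The second lemma says that $\rho$ is almost conserved and moves with speed at most $C \lambda$.

\begin{lem} \label{L:Flux}
We have $\partial_t \rho = \dv \bj + q$, where
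\[
|\bj| \leq C \lambda \rho + n_2, \qquad \nrm{q}_{L^1} \lesssim \eps^4 ,
\]
and $n_2$ is negligible.
\end{lem}

\begin{proof}
Equation \eqref{SM} can be written as $\partial_t \varphi = \partial_\ell (\varphi \times \partial_\ell \varphi)$.
Thus $\partial_t \phi = \partial_\ell W_\ell$ with $W_\ell := \chi * (\varphi \times \partial_\ell \varphi)$,
and the identity holds with
\[
\bj_\ell := 2 \, \partial_m \phi \cdot \partial_m W_\ell, \qquad
q := - 2 \, \partial_m \partial_\ell \phi \cdot \partial_m W_\ell .
\]

To bound $\bj$, write
\[
\partial_m W_\ell = \varphi \times \partial_m \partial_\ell \phi
+ \int \partial_m \chi(h) \, (\varphi^h - \varphi) \times \partial_\ell \varphi^h \, dh .
\]
Since $\nrm{\varphi^h - \varphi}_{L^4} \leq |h| \eps$, the integral has size $O(\eps^2)$ in $L^2$.
Its contribution to $|\bj|$ has size $O(\eps^3)$ in $L^{4/3}$, and is negligible. The other term
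contributes at most
\[
2 |\nabla \phi| |\nabla^2 \phi| \leq \lambda \rho + \lambda^{-1} |\nabla^2 \phi|^2
\leq (1 + C_1) \lambda \rho + \lambda^{-1} \dv Y ,
\]
by Lemma \ref{L:Bern} applied to $\nabla \phi$. Here $\nrm{Y}_{L^2} \lesssim \eps^2$, so the last term
is negligible as well.

The source $q$ looks cubic, but the constraint $|\varphi| = 1$ makes it quartic. We have
\begin{align*}
q &= - 2 \iint \nabla \chi(h) \cdot \nabla \chi(h') \,
\det \big( \varphi^h, \partial_\ell \varphi^h, \partial_\ell \varphi^{h'} \big) \, dh \, dh' \\
&= - \iint \nabla \chi(h) \cdot \nabla \chi(h') \,
\det \big( \varphi^h - \varphi^{h'}, \partial_\ell \varphi^h, \partial_\ell \varphi^{h'} \big) \, dh \, dh' ,
\end{align*}
where the second line comes from symmetrizing in $h$ and $h'$. We claim that for $p, p' \in \Sp^2$ and
vectors $X \perp p$, $X' \perp p'$,
\begin{equation}
|\det(p - p', X, X')| \leq \tfrac32 |p - p'|^2 |X| |X'| .
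\label{Det}
\end{equation}
Indeed, let $d := p - p'$, and let $d^\top$ be its projection onto the plane $p^\perp$. Three vectors in
that plane have determinant zero, so
\[
\det(d, X, X') = (d \cdot p) \det(p, X, X') + (X' \cdot p) \det(d^\top, X, p) .
\]
As $d \cdot p = \frac12 |d|^2$ and $X' \cdot p = X' \cdot d$, this proves \eqref{Det}.
H\"older's inequality now gives
\[
\nrm{q}_{L^1} \leq \tfrac32 \eps^4 \iint |\nabla \chi(h)| \, |\nabla \chi(h')| \, |h - h'|^2 \, dh \, dh'
\lesssim \eps^4 . \qedhere
\]
\end{proof}

\subsection{Construction of the weight and the gauge}

\begin{proof}[Proof of Proposition \ref{P:Weight}]
Choose a smooth, nondecreasing, nonconstant $\zeta : \R \to \R$ with $\zeta'$ supported in
$[-1/2, 1/2]$. The function $\beta(x) := \zeta(x_1 / |x|)$ is bounded, and its distributional gradient is
\[
\nabla \beta(x) = \zeta' \Big( \frac{x_1}{|x|} \Big) \frac{x_2}{|x|^3} \, (x_2, -x_1) .
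\]
This is smooth away from the origin and homogeneous of degree $-1$. On its support
$|x_2| \geq |x| / 2$. Let $\kappa \geq 0$ be the restriction of $\partial_1 \beta$ to $\Sp^1$, and
normalize $\zeta$ so that $\int_{\Sp^1} \kappa = 1$. Then
\begin{equation}
|K^\kappa| = \partial_1 \beta, \qquad |\nabla \beta| \leq 2 \partial_1 \beta .
\label{Match}
\end{equation}

Define
\[
B := \beta * \rho, \qquad
r := |K^\kappa * n_1| + 2 |\partial_1 \beta * n_2| + |\beta * q| .
\]
Then $B$ is smooth with bounded derivatives, and $b = \partial_1 \beta * \rho$. Since $\rho \geq 0$,
\eqref{Match} gives $|\nabla B| \leq 2 b$. By Lemma \ref{L:Flux} and \eqref{Match},
\[
|\partial_t B| = |\partial_\ell \beta * \bj_\ell + \beta * q|
\leq 2 \partial_1 \beta * |\bj| + |\beta * q| \leq C \lambda b + r .
\]
By \eqref{Aformula}, Lemma \ref{L:Curv}, and \eqref{Match},
\[
|A^\kappa_x| = |K^\kappa * F_{12}| \leq \partial_1 \beta * |G| + |K^\kappa * n_1| \leq C b + r .
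\]
This proves \eqref{W1} with an absolute constant $C_0$. The bounds on $B$, $b$, and $\nabla b$ in
\eqref{W2} follow from \eqref{rho} and \eqref{Kernel}. The bound on $r$ follows from \eqref{Negl} and
$\nrm{\beta * q}_{L^1_t L^\infty_x} \lesssim \nrm{q}_{L^1}$.
\end{proof}

\end{document}
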